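# Overhanging three-dimensional water waves and non-compact continua of doubly periodic waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that genuinely three-dimensional, doubly periodic, overhanging travelling water waves exist for all values of gravity and depth and every positive surface tension. They are obtained from a global dimension-breaking theorem that applies to two-dimensional waves of large amplitude. We show that the bifurcating continua are never compact, and that the same holds for those issuing from the flat state. We also prove that Crapper's waves are the only non-flat two-dimensional periodic pure capillary waves on deep water, with no symmetry or positivity assumption. The main tool is the degree for torus-equivariant gradient maps.

## 1. Introduction

### 1.1 The problem

Consider an irrotational fluid of unit density, with gravity $g\ge0$, surface tension $\sigma>0$ and depth $h\in(0,\infty]$. A wave travels along the $x$-axis with speed $c$. Choose a unit of length $L$ and put
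$$a=c^2L/\sigma,\qquad \gamma=gL^2/\sigma,\qquad d=h/L .$$

Let $\Lambda=2\pi A\mathbb Z^2$, with $\det A>0$, be a horizontal lattice. We write $\Lambda_{\mu,l}$ when $A^{-1}(x,y)=(x,\mu x+ly)$ with $l>0$.

A *surface* $\Sigma$ is the image of an embedding $X:\mathbb R^2\to\{z>-d\}$ such that $X(\xi)-A\xi$ is $2\pi\mathbb Z^2$-periodic. It need not be a graph. Let $\Omega$ be the fluid region, $\nu$ its outer normal, and $H=\operatorname{div}_\Sigma\nu$. Integrals are over one period cell. We fix the mean level by $\int_\Sigma z\nu_3=0$.

The relative velocity is $u=e_1+\nabla\varphi$. Here $\varphi$ is periodic and harmonic, has finite Dirichlet integral, and satisfies $u\cdot\nu=0$ on $\partial\Omega$. The surface is a *wave* if
$$H+p=\text{const on }\Sigma,\qquad p:=\gamma z+\tfrac a2|u|^2. \tag{1}$$
A wave is *genuinely three-dimensional* if no one-parameter group of horizontal translations preserves it. It is *overhanging* if $\nu_3<0$ somewhere.

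### 1.2 Previous results

Small three-dimensional waves were constructed by Reeder–Shinbrot [RS], Craig–Nicholls [CN], Groves–Haragus [GH] and Barbieri–Berti–Mazzucchelli [BBM], and without surface tension by Iooss–Plotnikov [IP]. Haragus–Truong–Wahlén [HaTW] proved local dimension-breaking bifurcation from *small* periodic two-dimensional waves.

The first global result is due to Hilder–To–Wahlén [HTW]. They obtain global curves from the flat state in finite depth, and they allow Beltrami vorticity. Their surfaces are graphs. One of their alternatives is that the curve closes up, so it need not leave a compact set.

Overhanging waves are known in two dimensions. For $\gamma=0$ and $d=\infty$, Crapper [Cr] found the profiles
$$\Gamma_b:\quad x+iz=t+\frac{4i}{1+be^{-it}}+i\cdot\text{const},\qquad a=a_b:=\frac{1-b^2}{1+b^2}. \tag{2}$$
They are embedded exactly for $b<b_*$, where $\sqrt2-1<b_*<1/2$. Their maximal inclination is $4\arctan b$, so they overhang for $b>\sqrt2-1$. They persist under weak gravity and in large finite depth [AAW, dB]. Okamoto–Shōji [OS] excluded secondary two-dimensional bifurcation from them. Okamoto [Ok] proved their uniqueness under a positivity hypothesis.

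In three dimensions, Akers–Reeger [AR] computed overhanging waves numerically in an approximate model. To my knowledge no existence proof was available.

### 1.3 New results

**Theorem 1.** *Let $g\ge0$, $\sigma>0$, $h\in(0,\infty]$, $\mu\in\mathbb R$, $b\in(0,b_*)$ and $\varepsilon>0$. For every sufficiently small $L$ (every $L$ if $g=0$ and $h=\infty$) there are $l>0$ and a genuinely three-dimensional $\Lambda_{\mu,l}$-periodic wave, with $a=a_b$, that is $\varepsilon$-close in $C^2$ to $\Gamma_b\times\mathbb R$.*

*In particular, overhanging genuinely three-dimensional waves exist for all $g,\sigma,h$.*

To state the global results, put
$$\rho(\Sigma)=\min\{\operatorname{reach}\Sigma,\ 1/\max|z|,\ d+\min z\}.$$
Thus $\rho\to0$ means that the curvature or the height blows up, or that the surface approaches itself or the bottom. The topology on waves is defined in Section 3.

Let $\Gamma\times\mathbb R$ be a $y$-invariant wave of minimal period $2\pi$. In Section 2 we define the second variation $Q_{\mu,l}$ on normal perturbations $f(s)e^{ily}$, where $f$ has Floquet exponent $\mu$. We call $\Gamma$ *nondegenerate* if the kernel of $Q_{0,0}$ on $\{\int f\,ds=0\}$ is spanned by the translation mode $\nu_1$. We call $l$ *critical* if $Q_{n\mu,nl}$ has a nontrivial kernel for some $n\ge1$.

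**Theorem 2.** *Fix $a,\gamma,d,\mu$, and let $\Gamma$ be nondegenerate.*

*(a) Let $l_0$ be critical. Then $(\Gamma\times\mathbb R,l_0)$ lies in a non-compact connected set $\mathcal C$ of pairs $(\Sigma,l)$, where $\Sigma$ is a $\Lambda_{\mu,l}$-periodic wave. Near this point, all members of $\mathcal C$ other than its translates are genuinely three-dimensional, and such members accumulate at it. Moreover, $\inf_{\mathcal C}\rho=0$, or $\inf_{\mathcal C}l=0$, or $\mathcal C$ contains a $y$-invariant wave that is not a translate of $\Gamma\times\mathbb R$.*

*(b) Critical values exist whenever $Q_{\mu,0}$ takes a negative value. In deep water this holds for some $\mu$ if the maximal inclination $\theta_{\max}$ of $\Gamma$ is less than $\pi/2$ and $c^4\cos\theta_{\max}>4g\sigma$.*

For Crapper's waves the third alternative can be removed.

**Theorem 3.** *Let $\gamma=0$, $d=\infty$, $\mu=0$ and $a=a_b$ with $0<b<b_*$. There is a connected set $\mathcal C$ of pairs $(\Sigma,l)$, with $\Sigma$ a wave even in $x$, that bifurcates from $\Gamma_b\times\mathbb R$ and satisfies $\inf_{\mathcal C}\min(\rho,l)=0$. All its members are genuinely three-dimensional, except for $\Gamma_b\times\mathbb R$ and its half-period translate at a discrete set of values of $l$.*

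This uses the following classification, which removes the hypothesis in [Ok].

**Theorem 4.** *Let $a>0$, and let $v\not\equiv0$ be a smooth real $2\pi$-periodic solution of $|D|v=a\sinh v$. Then, after a translation,*
$$v=2\log\left|\frac{1-be^{int}}{1+be^{int}}\right|,\qquad b^2=\frac{n-a}{n+a},$$
*for an integer $n>a$. Consequently, every non-flat periodic two-dimensional pure capillary wave on deep water is a Crapper wave.*

The same method excludes compact continua from the flat state. For $K$ in the dual lattice with $K_1\neq0$, put $a_K=(\gamma+|K|^2)|K|\tanh(|K|d)/K_1^2$.

**Theorem 5.** *Fix $\gamma,d,\Lambda$ and let $a$ vary. Each point $(\text{flat},a_K)$ lies in the closure of the set of non-flat waves. On its connected component in this closure, $\sup a=\infty$ or $\inf\rho=0$. If $\Lambda$ is invariant under $y\mapsto-y$, the same holds within the class of waves even in $y$.*

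The last class contains the diamond waves of [RS]. No non-resonance condition is needed.

These results have some limitations. The waves in Theorem 1 are steep but vary only weakly in $y$. We do not decide which global alternative occurs, and $2\pi/l$ need not be the minimal transverse period. The continua in Theorem 5 may also contain two-dimensional waves.

### 1.4 Method

The key idea comes from Gołębiewska–Rybicki–Stefaniak [GRS], who study periodic orbits of $S^1$-symmetric Newtonian systems. An equilibrium of Brouwer index zero can still have a nonzero bifurcation index in the Euler ring $U(\mathbb T^2)$, because the product of a spatial and a temporal class is nonzero. If all bifurcation indices have the same sign, the continua are non-compact.

Here $y$ plays the role of time. The translates of a two-dimensional wave form a circle of equilibria, whose Brouwer index is zero. The common sign comes from monotonicity in the transverse wavenumber, a property used by Rousset–Tzvetkov [RT] to study instability. To apply the degree to overhanging surfaces, we construct a global variational chart from conformal parametrisations. Such parametrisations were used numerically in [AR].

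## 2. The second variation

Let
$$\mathcal F(\Sigma)=\operatorname{Area}(\Sigma)+\frac\gamma2\int_\Sigma z^2\nu_3-\frac a2\int_\Omega|\nabla\varphi|^2 .$$
We have $-\frac12\int_\Omega|\nabla\varphi|^2=\min_\psi\int_\Omega(\psi_x+\frac12|\nabla\psi|^2)$. Hence the derivative of $\mathcal F$ under a deformation with normal velocity $f$ is $\int_\Sigma(H+p-\frac a2)f$. Preserving the mean level requires $\int_\Sigma f=0$. So waves are exactly the constrained critical points of $\mathcal F$.

Differentiating $\int_\Omega u\cdot\nabla\psi=0$ shows that the shape derivative $\dot\varphi$ satisfies
$$\int_\Omega\nabla\dot\varphi\cdot\nabla\psi=-\int_\Sigma f\,u\cdot\nabla\psi .$$
The constrained second variation at a wave is therefore
$$Q(f)=\int_\Sigma f\,\delta(H+p)=\int_\Sigma\big(|\nabla f|^2+Wf^2\big)-a\,\mathcal D(f), \tag{3}$$
where $W=-|\mathrm{II}|^2+\gamma\nu_3+\frac a2\partial_\nu|u|^2$ and
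$$\mathcal D(f)=\int_\Omega|\nabla\dot\varphi|^2=\sup_\psi\Big\{2\int_\Sigma f\,u\cdot\nabla\psi-\int_\Omega|\nabla\psi|^2\Big\}.$$
Since $u$ is tangent to $\Sigma$, the trace theorem gives $\mathcal D(f)\le C\|f\|_{H^{1/2}}^2$. Thus $Q$ has finite index and nullity, and smooth eigenfunctions.

Now let $\Sigma=\Gamma\times\mathbb R$. Let $s$ be arclength on $\Gamma$, $q$ the tangential velocity, and $\Omega_0$ the planar fluid region. Consider complex $f,\psi$ that are multiplied by $e^{2\pi i\mu}$ under $x\mapsto x+2\pi$, with $\psi$ smooth and of bounded support in $z$. For $l\ge0$ define
$$Q_{\mu,l}(f)=\int_\Gamma\big(|f_s|^2+(l^2+W)|f|^2\big)\,ds-a\,\mathcal D_{\mu,l}(f),$$
$$\mathcal D_{\mu,l}(f)=\sup_\psi\Big\{2\operatorname{Re}\int_\Gamma qf\bar\psi_s\,ds-\int_{\Omega_0}\big(|\nabla\psi|^2+l^2|\psi|^2\big)\Big\}.$$
For the lattice $\Lambda_{\mu,l}$, Fourier expansion in $y$ gives, up to positive factors,
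$$Q|_{\{\int f=0\}}=Q_{0,0}|_{\{f\text{ real},\,\int f=0\}}\ \oplus\ \bigoplus_{n\ge1}Q_{n\mu,nl}. \tag{4}$$

**Lemma 6.** *The eigenvalues of $Q_{\mu,l}$ are continuous and strictly increasing in $l>0$. They are all positive for $l\ge l_1$, with $l_1$ independent of $\mu$. Each interval $[\delta,\infty)$ with $\delta>0$ contains only finitely many critical values. A critical value exists if $Q_{\mu,0}$ takes a negative value.*

*Proof.* For $0<l<l'$ the definition gives
$$(l/l')^2\,\mathcal D_{\mu,l}\le\mathcal D_{\mu,l'}\le\mathcal D_{\mu,l}.$$
For $l\ge\delta$, the trace theorem and interpolation give $a\mathcal D_{\mu,l}(f)\le\frac12\|f_s\|^2+C_\delta\|f\|^2$, uniformly in $\mu$ modulo $1$. The first two assertions follow by min–max.

For $l\ge\delta$, only the forms $Q_{n\mu,nl}$ with $n<l_1/\delta$ can be degenerate. Each has finitely many nonpositive eigenvalues at $l=\delta$, and each eigenvalue vanishes at most once. This proves the third assertion.

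Finally, exchanging two suprema shows that $\mathcal D_{\mu,l}(f)\uparrow\mathcal D_{\mu,0}(f)$ as $l\downarrow0$. So if $Q_{\mu,0}(f)<0$, the lowest eigenvalue is negative for small $l$ and must cross zero. ∎

## 3. A global chart

Fix $\alpha\in(0,1)$. Let $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$, and let $\mathfrak X$ be the space of mean-zero maps in $C^{2,\alpha}(\mathbb T^2,\mathbb R^3)$. For $U\in\mathfrak X$ put
$$X=A\xi+U+z_Ue_3,\qquad N=\partial_1X\times\partial_2X .$$
Since $\int N_3\,d\xi=4\pi^2\det A$, the mean-level condition determines the constant $z_U$.

Let $\mathcal U\subset\mathfrak X$ be the open set on which $X$ is an embedding above the bottom. There $N=|N|\nu$. The torus acts by $U\mapsto U(\cdot+t)$, which translates the surface by $-At$.

Define
$$M=\Big(\int\partial_iX\cdot\partial_jX\,d\xi\Big)_{ij},\qquad E=\sqrt{\det M},\qquad \tau=EM^{-1},$$
$$J(U)=\mathcal F(\Sigma)-\operatorname{Area}(\Sigma)+E .$$
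Thus we replace the area by the Dirichlet energy, minimised over flat conformal structures. Write $\Delta_\tau=\tau^{ij}\partial_i\partial_j$ and $\langle U,V\rangle_\tau=\int\tau^{ij}\partial_iU\cdot\partial_jV$. With $\bar p=\int pN_3/\int N_3$, we get
$$dJ(U)V=\langle U,V\rangle_\tau+\int(p-\bar p)N\cdot V .$$
The field $(p-\bar p)N$ has mean zero. For the vertical component this is the definition of $\bar p$, and for the others it follows from translation invariance. Hence
$$dJ(U)V=\langle U-\mathcal K(U),V\rangle_\tau,\qquad \mathcal K(U)=\Delta_\tau^{-1}\big[(p-\bar p)N\big]. \tag{5}$$

**Lemma 7.** *The functional $J$ and the map $\mathcal K$, with values in $C^{3,\alpha}$, are smooth in $(U,A,a,\gamma)$. They and their derivatives are continuous in $1/d\geq0$. The solutions of $U=\mathcal K(U)$ in $\mathcal U$ are smooth and correspond bijectively to waves.*

*Proof.* Truncate $\Omega$ at a level $z=-z_0$ below the surface. The weak Neumann problem then acquires the boundary term $\int_{z=-z_0}\psi\,|D|\tanh((d-z_0)|D|)\varphi$. In lattice coordinates this form on $H^{1/2}$ is smooth in $A$ and continuous in $1/d\ge0$.

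Locally in $U$, pull back to a fixed domain by $C^{2,\alpha}$ diffeomorphisms that extend the change of $X$ linearly. The Lax–Milgram lemma, and Schauder estimates near the surface, show that $p\circ X\in C^{1,\alpha}$ has the stated dependence. So do $J$ and $\mathcal K$. The same gain of one derivative holds in higher Hölder spaces, so fixed points are smooth.

At a fixed point, $\Delta_\tau X=(p-\bar p)N$ is normal. Choose a linear complex coordinate $\zeta$ in which $M$ is a multiple of the identity. Then $X_\zeta\cdot X_\zeta$ is holomorphic and periodic, hence constant. Its mean vanishes by the choice of $\zeta$. So $X$ is conformal, which gives $\Delta_\tau X=-HN$ and hence (1).

Conversely, uniformisation of the torus $\Sigma/\Lambda$ gives a parametrisation whose metric is pointwise proportional to a constant matrix. It is unique up to a translation of $\xi$, which is fixed by the condition that $U$ has mean zero. If $\Sigma$ is a wave, this $U$ solves $U=\mathcal K(U)$. ∎

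We topologise waves through $U$. The next lemma is an analogue of the comparison between energy and area in [EM].

**Lemma 8.** *At a wave, the Hessian of $J$ is equivalent to the direct sum of $Q|_{\{\int f=0\}}$ and a positive definite form. The equivalence commutes with the symmetries of the wave.*

*Proof.* Identify $\mathfrak X$ with the variations $\delta X$ satisfying $\int N\cdot\delta X=0$, modulo $\partial_1X$ and $\partial_2X$. Use linear coordinates in which $M$ is a multiple of the identity.

Write the metric of a deformation as $|N_\epsilon|\exp(\epsilon S+O(\epsilon^2))$, with trace-free symmetric exponent. Since $S^2=\frac12|S|^2I$, expanding the determinant gives
$$E-\operatorname{Area}=\frac{\epsilon^2}4\int_\Sigma|S-\bar S|^2+o(\epsilon^2),$$
where $\bar S$ is the area average. Therefore
$$d^2J=Q(\delta X\cdot\nu)+\tfrac12\int_\Sigma|S-\bar S|^2 .$$

For tangential variations $\delta X=dX(w)$, the map $w\mapsto S$ is a constant-coefficient Cauchy–Riemann operator on the torus. Its kernel consists of the constants, and its range consists of the tensors with $\int S\,d\xi=0$. Hence every variation splits uniquely into a tangential one and one with constant $S$.

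These two summands are orthogonal for $d^2J$. On the first, $d^2J$ is positive definite. On the second, $\delta X\mapsto\delta X\cdot\nu$ is a bijection onto the mean-zero functions, and $d^2J=Q$. ∎

From now on $\lambda\in(0,\infty)$ denotes either $l$ or $a$. We work in $\mathfrak X$, or in the subspace fixed by a reflection or by the $y$-translations. The map $\mathcal K$ preserves these subspaces. For a reflection we use a basis of $\Lambda$ that it permutes up to sign.

Let $G$ be a torus of translations preserving the chosen space, and let $\mathcal S$ be the set of solutions $(U,\lambda)$ in it. By Lemma 7 and the compactness of $C^{3,\alpha}\subset C^{2,\alpha}$, the set $\mathcal S$ is locally compact.

**Lemma 9.** *Let $Z\subset\mathcal S$ be compact and $G$-invariant. A neighbourhood of $Z$ in $\mathcal S$ is equivariantly homeomorphic, preserving $\lambda$, to the critical set of a smooth family $j_\lambda$ of invariant functions on open subsets of a finite-dimensional representation. At corresponding points, $d^2j_\lambda$ and $d^2J$ have the same kernel and negative space, as representations of the isotropy group.*

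*Proof.* Let $P_n$ be the square Fourier partial sum and $\Pi=I-P_n$. Jackson's inequality and the bound on Lebesgue constants give $\|\Pi\|_{C^{3,\alpha}\to C^{2,\alpha}}=O(n^{-1}\log^2n)$.

Choose $r>0$ so that $\mathcal K$ and $D_U\mathcal K$ are defined and bounded into $C^{3,\alpha}$ within distance $2r$ of $Z$. Then choose $n$ so that $\|\Pi\mathcal K\|\le r/2$ and $\|\Pi D_U\mathcal K\|\le1/2$ there, in the norm of $\mathfrak X$.

Let $e\in\operatorname{ran}P_n$ with $\operatorname{dist}((e,\lambda),Z)<r$. By contraction, $w=\Pi\mathcal K(e+w,\lambda)$ has a unique solution $w(e,\lambda)$ with $\|w\|\le r$. It is smooth and equivariant. Put $j_\lambda(e)=J(e+w(e,\lambda),\lambda)$.

The projection $P_n$ is orthogonal for every $\langle\cdot,\cdot\rangle_\tau$. So by (5), $e$ is critical for $j_\lambda$ exactly when $e+w$ is a solution. Every solution within $r/2$ of $Z$ arises in this way.

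At a solution, the operator $B=\Pi D_U\mathcal K$ on $\operatorname{ran}\Pi$ is symmetric for $\langle\cdot,\cdot\rangle_\tau$. If $\|V\|_\tau=1$, iterating the Cauchy–Schwarz inequality gives
$$\|BV\|_\tau\le\|B^{2^m}V\|_\tau^{2^{-m}}\le\tfrac12\,(C\|V\|_{\mathfrak X})^{2^{-m}}\longrightarrow\tfrac12 .$$
Hence $d^2J$ is positive definite on $\operatorname{ran}\Pi$. The graph of $D_ew$ is a $d^2J$-orthogonal complement of this space, and on it $d^2J=d^2j_\lambda$. ∎

## 4. The degree argument

The Euler ring $U(G)$ of a torus $G$ is the free abelian group on classes $[G/G']$, where $G'$ runs over the closed subgroups. Its unit is $\mathbb I=[G/G]$. We use the following facts about Gęba's degree for gradients of invariant functions in finite dimensions [Ge, Ry, GR]; see also [GRS, §2].

**(D1)** A compact invariant set of critical points that is open in the critical set has a degree in $U(G)$. The degree is additive. For a family over a compact interval, it is constant on the slices of any compact invariant set that is open in the critical set of the family.

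**(D2)** The degree equals the equivariant Euler characteristic of the Conley index. For a nondegenerate critical orbit, this index is the Thom space of the negative bundle of the Hessian.

**(D3)** The Euler characteristic is multiplicative under smash products. The representation sphere of a trivial real line has characteristic $-\mathbb I$. That of a nontrivial complex character with kernel $G'$ has characteristic $\mathbb I-[G/G']$. For subgroups $G',G''$ of codimension one, the product $[G/G'][G/G'']$ equals $[G/(G'\cap G'')]$ if the intersection has codimension two, and is zero otherwise.

Suppose that $\mathcal O_1,\dots,\mathcal O_k$ are distinct $G$-orbits that solve the equation for every $\lambda$. Suppose that each is nondegenerate outside a locally finite set of $\lambda$. Let $\iota_i(\lambda)$ be the element assigned to $\mathcal O_i$ by (D2). By Lemma 9 it does not depend on the reduction. Put $\mathcal T=\bigcup_i\mathcal O_i\times(0,\infty)$.

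**Proposition 10.** *Assume that some additive map $\pi:U(G)\to\mathbb Z$ satisfies*
$$\pi\big(\iota_i(\lambda+)-\iota_i(\lambda-)\big)>0$$
*whenever $\mathcal O_i$ is degenerate at $\lambda$. Then every degenerate orbit $\mathcal O_i\times\{\lambda\}$ lies in a non-compact component of $\overline{\mathcal S\setminus\mathcal T}$.*

*Proof.* Let $\mathcal N$ be the union of $\overline{\mathcal S\setminus\mathcal T}$ and the degenerate orbits in $\mathcal T$. It is closed in $\mathcal S$. By the implicit function theorem on a slice, it contains no nondegenerate orbit of $\mathcal T$.

Suppose that the component of $\mathcal N$ containing the given orbit is compact. In a locally compact Hausdorff space, a compact component lies in a compact open set. So it lies in a compact, relatively open set $Z\subset\mathcal N$. This set is invariant because $G$ is connected. Moreover, $Z\setminus\mathcal T$ is open in $\mathcal S$, and $Z\cap\mathcal T$ is a finite nonempty union of degenerate orbits $\mathcal O_i\times\{\lambda_j\}$.

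Take a compact interval $I$ whose interior contains all parameter values occurring in $Z$. Apply Lemma 9 to $Z\cup\bigcup_i\mathcal O_i\times I$. For $\lambda$ different from all $\lambda_j$, the slice $Z_\lambda$ has a degree $\deg Z_\lambda$. By (D1) it is locally constant, and it vanishes at the endpoints of $I$.

Over a small closed interval around $\lambda_j$, add to $Z$ the branches of those $\mathcal O_i$ for which $\mathcal O_i\times\{\lambda_j\}\subset Z$. The resulting set is compact, and open in the solution set over that interval. Hence $\deg Z_\lambda+\sum_i\iota_i(\lambda)$, summed over these $i$, has the same value on both sides of $\lambda_j$. Summing over $j$ gives
$$\sum_{\mathcal O_i\times\{\lambda_j\}\subset Z}\big(\iota_i(\lambda_j+)-\iota_i(\lambda_j-)\big)=0 .$$
Applying $\pi$ gives a contradiction.

The component is therefore non-compact. In particular, no degenerate orbit is isolated in $\mathcal N$, so $\mathcal N=\overline{\mathcal S\setminus\mathcal T}$. ∎

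The next lemma gives non-compactness a geometric meaning.

**Lemma 11.** *Fix $\gamma$, $d$ and $\delta>0$.*

*(i) The waves with $\rho\ge\delta$, with $a\in[0,1/\delta]$, and with $A$ in a compact set of invertible matrices form a compact set.*

*(ii) For fixed $a$ and $\mu$, every $\Lambda_{\mu,l}$-periodic wave with $\rho\ge\delta$ and $l$ sufficiently large is $y$-invariant.*

*Proof.* (i) The bound on $\rho$ gives uniform local $C^{1,1}$ graph representations, uniform separation of sheets, and bounded area per cell. Energy and Schauder estimates for the Neumann problem bound $u$ in $C^{0,\alpha}$. Since $H$ is bounded, so is the constant in (1). Equation (1) then gives uniform $C^{2,\alpha}$ bounds on the local graphs, and iteration bounds all derivatives.

A subsequence thus converges smoothly, with multiplicity one, to an embedded wave. The normalised uniformising maps depend continuously on the metric, so the corresponding $U$ converge.

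(ii) Suppose that $\Sigma_j$ are such waves, not $y$-invariant, with $l_j\to\infty$. Use the sublattices generated by $(2\pi,-2\pi\mu/l_j)$ and $(0,2\pi\lfloor l_j\rfloor/l_j)$. By (i), a subsequence converges smoothly to a wave, which is $y$-invariant and $2\pi$-periodic in $x$. Write $\Sigma_j$ as a normal graph $\eta_j$ over the limit. Then $\eta_j$ has period $2\pi/l_j$ in $y$.

The function $f_j=\nu\cdot e_2\not\equiv0$ on $\Sigma_j$ equals $-\partial_y\eta_j$ times a factor tending smoothly to $1$. Poincaré's inequality in $y$ gives $\|f_j\|_{L^2}\le Cl_j^{-1}\|f_j\|_{H^1}$. On the other hand, $Q(f_j)=0$ by translation invariance. So (3) and interpolation give $\|f_j\|_{H^1}\le C\|f_j\|_{L^2}$. This is a contradiction. ∎

**Proof of Theorem 2(a).** Parametrise $\Gamma$ with constant speed, so that $x(\xi_1)-\xi_1$ is periodic with mean zero. Then
$$X=\big(x(\xi_1),\,(\xi_2-\mu\xi_1)/l,\,z(\xi_1)\big)$$
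has constant metric. The corresponding $U_\Gamma$ depends only on $\xi_1$, and is independent of $\mu$ and $l$.

Take $G=\mathbb T^2$, and let $\mathcal O$ be the orbit of $U_\Gamma$. Its isotropy group is $G_0=\{0\}\times S^1$, which acts with weight $n$ on the $n$-th summand of (4). By Lemma 8, $\mathcal O$ is degenerate exactly at the critical values of $l$.

Let $m_0$ be the index of the first summand in (4), and $m_n(l)$ the complex index of $Q_{n\mu,nl}$. The negative space extends to a representation of $\mathbb T^2$ through the second projection. So the negative bundle is the product of $\mathbb T^2/G_0$ and that representation. By (D2) and (D3),
$$\begin{aligned}\iota(l)&=(-1)^{m_0}\,[\mathbb T^2/G_0]\prod_{n\ge1}\big(\mathbb I-[\mathbb T^2/(S^1\times\mathbb Z_n)]\big)^{m_n(l)}\\&=(-1)^{m_0}\Big([\mathbb T^2/G_0]-\sum_{n\ge1}m_n(l)\,[\mathbb T^2/(\{0\}\times\mathbb Z_n)]\Big).\end{aligned} \tag{6}$$

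Let $\pi$ be $(-1)^{m_0}$ times the sum of the coefficients of the finite subgroups. By Lemma 6, the jump of $\pi\iota$ at a critical value $l$ is $\sum_n\dim_{\mathbb C}\ker Q_{n\mu,nl}>0$. Proposition 10 yields a non-compact component $\mathcal C$.

A wave fails to be genuinely three-dimensional exactly when $U$ has infinite isotropy. Every $U$ near $U_\Gamma$ has a nonzero Fourier coefficient at some $(m,0)$ with $m\ne0$. So its isotropy is infinite only if it is $y$-invariant. By nondegeneracy, $\mathcal O$ is isolated among $y$-invariant solutions. This proves the local assertion.

If all three alternatives failed, then $l$ would be bounded above on $\mathcal C$ by Lemmas 6 and 11(ii). Lemma 11(i) would then make $\mathcal C$ compact. ∎

**Proof of Theorem 5.** Take $\mathcal O=\{0\}$ and $\lambda=a$. Let $G=\mathbb T^2$, or the circle of $x$-translations in the $y$-even class. At the flat state, (3) has the symbol
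$$\gamma+|K|^2-\frac{aK_1^2}{|K|\tanh(|K|d)}.$$
The negative space is a sum of nontrivial complex characters, and their number increases strictly at each $a_K$. By (D3), this number equals $\pi\iota(a)$, where $\pi$ is minus the sum of the coefficients of the codimension-one subgroups. So Proposition 10 applies.

By Lemma 11(i), it remains to exclude non-flat waves with $\rho\ge\delta$ and $a\to0$. A limit of such waves satisfies $H+\gamma z=C$. Its highest and lowest points give $\gamma\max z\le C\le\gamma\min z$. If $\gamma>0$, the limit is flat. If $\gamma=0$, it is minimal, so $z$ is harmonic on a torus and the limit is again flat. But the flat state is nondegenerate at $a=0$, so the implicit function theorem excludes non-flat solutions near it. ∎

## 5. Two-dimensional waves on deep water

Let $d=\infty$, and let $\Gamma$ be any smooth embedded $2\pi$-periodic curve of mean level zero. Let $Z=x+iz$ be the inverse of the complex potential. It maps the lower half of the $w$-plane conformally onto $\Omega_0$, and $Z(w)-w$ is periodic and bounded.

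Write $Z'=e^{\omega}$ with $\omega=v+i\theta$, so that $\omega\to0$ at infinite depth. On the boundary $w=t$, primes denote $t$-derivatives and $\langle\cdot\rangle$ denotes the mean over a period. Then
$$q=e^{-v},\quad ds=dt/q,\quad \theta'=-|D|v,\quad \kappa:=q\theta'=-H,\quad \tfrac12\partial_\nu|u|^2=q^2\kappa .$$
Since $\int H\,dx=0$, $\int z\,dx=0$ and $\int q^2dx=\operatorname{Re}\int e^{-\omega}dt=2\pi$, every such curve satisfies
$$\int\big(H+\gamma z+\tfrac a2(q^2-1)\big)\,dx=0. \tag{7}$$
So the integrand vanishes identically on a wave. Also,
$$e^v\big(H+\tfrac a2(q^2-1)\big)=|D|v-a\sinh v. \tag{8}$$
Thus pure capillary waves solve the equation in Theorem 4.

### 5.1 Negative directions

Let $\Gamma$ be a wave and $k>0$. Let $F$ be $e^{-ikt}$ times a smooth periodic function with bounded holomorphic extension to the lower half-plane. We claim that
$$Q_{-k,0}(Fe^{-i\theta})=\int_0^{2\pi}\Big(q|F'|^2-(a-2\gamma z)\operatorname{Re}(iF'\bar F)+\gamma x'|F|^2\Big)dt. \tag{9}$$

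Put $f=Fe^{-i\theta}$. Here $W=-\kappa^2+\gamma\cos\theta+aq^2\kappa$, and
$$|f_s|^2-\kappa^2|f|^2=|F_s|^2+2\kappa\operatorname{Re}(iF_s\bar F).$$
By conformal invariance, $\mathcal D_{-k,0}(f)=\int\overline{qf}\,|D|(qf)\,dt$. The function $qf=Fe^{-\omega}$ has only negative frequencies, on which $|D|=i\partial_t$. Hence
$$\mathcal D_{-k,0}(f)=\int q^2\big(\operatorname{Re}(iF'\bar F)+\theta'|F|^2\big)\,dt .$$
The terms containing $q^2\theta'|F|^2$ cancel. The identity $2\kappa-aq^2=2\gamma z-a$ then gives (9).

**Proof of Theorem 2(b).** The first sentence is part of Lemma 6. For the second, note that $x'=1+|D|z$ and $\langle zx'\rangle=0$, so $\langle z\rangle\le0$. Also $\langle q\cos\theta\rangle=1$, so $\langle q\rangle\le1/\cos\theta_{\max}$. With $F=e^{-ikt}$, the right side of (9) is therefore at most
$$2\pi\big(k^2/\cos\theta_{\max}-ak+\gamma\big).$$
This is negative for some $k>0$ if $a^2\cos\theta_{\max}>4\gamma$, which is the stated condition. ∎

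### 5.2 Proof of Theorem 4

We use the following theorem of Heins [He, §29]. *Two nonconstant finite Blaschke products with the same critical points in the disc, counted with multiplicity, differ by postcomposition with an automorphism of the disc.* Continuation through a Riccati equation, as in Step 1, was used for capillary bubbles by Wegmann–Crowdy [WC].

In this proof $\omega$ is holomorphic in the unit disc, with $\operatorname{Re}\omega(e^{it})=v(t)$.

*Step 1: meromorphic continuation.* On the circle put $T=e^{i\operatorname{Im}\omega}$. The equation for $v$ becomes
$$\frac{dT}{dt}=\frac{ia}2\big(e^\omega-e^{-\omega}T^2\big).$$
Let $y_2=\exp\big(\frac{ia}2\int_0^te^{-\omega}T\big)$ and $y_1=Ty_2$. Then
$$y_1'=\tfrac{ia}2e^{\omega}y_2,\qquad y_2'=\tfrac{ia}2e^{-\omega}y_1,$$
and $y(t+2\pi)=e^{2\pi i\vartheta}y(t)$ for some $\vartheta\in\mathbb C$.

The coefficients are bounded and holomorphic for $\operatorname{Im}t>0$, and continuous up to the real axis. So $y$ extends holomorphically to the upper half-plane, with at most exponential growth. As a function of $\zeta=e^{it}$, the vector $e^{-i\vartheta t}y$ is therefore holomorphic in the punctured disc, with at most a pole at $0$.

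Thus $T$ is meromorphic in the disc, continuous up to the circle, and unimodular there. Hence $T=B_1/B_2$, where $B_1,B_2$ are finite Blaschke products without common zeros.

*Step 2: the two products have the same critical points.* Put $R=e^\omega/T$, which equals $e^v$ on the circle. With primes now denoting $\zeta$-derivatives, the Riccati equation reads
$$\zeta T'/T=\tfrac a2(R-1/R).$$
The left side is holomorphic at $0$. So $R$, and hence $T$, has neither a zero nor a pole there. It follows that $R(0)=\pm1$. Rewrite the equation as
$$\frac a2R-\frac{\zeta B_1'}{B_1}=\frac a{2R}-\frac{\zeta B_2'}{B_2}.$$
The left side can have poles only at zeros of $B_1$, and the right side only at zeros of $B_2$. So both sides are holomorphic. They are real on the circle, hence equal to the constant $\frac a2R(0)$.

On the circle, $\zeta B_j'/B_j\ge0$. If $R(0)=1$, we get $e^v\ge1$ and $e^{-v}\ge1$, so $v\equiv0$. Therefore $R(0)=-1$, and
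$$\frac{\zeta B_1'}{B_1}=\frac a2(1+R),\qquad \frac{\zeta B_2'}{B_2}=\frac a2\Big(1+\frac1R\Big). \tag{10}$$
In particular, both products are nonconstant. Dividing the two equations gives $B_1'=RT\,B_2'=e^\omega B_2'$.

*Step 3: integration.* By Heins's theorem, $B_1=\phi\circ B_2$ for an automorphism $\phi$, and so $e^\omega=\phi'(B_2)$. Multiplying both products by a unimodular constant, we may assume that $\beta=\phi^{-1}(0)\in[0,1)$. Write $B_2(e^{it})=e^{i\chi(t)}$. Then, using (10),
$$e^v=\frac{1-\beta^2}{1+\beta^2-2\beta\cos\chi},\qquad \frac{d\chi}{dt}=\frac{a(1-\beta\cos\chi)}{1-\beta^2}.$$
Since $v\not\equiv0$, we have $\beta>0$. The minimal period of $v$ is $2\pi\sqrt{1-\beta^2}/a$. It must equal $2\pi/n$ for an integer $n$, and then $n>a$.

So $a$ and $n$ determine $\beta$, and hence determine $v$ up to translation. Direct substitution shows that the function in the statement is a solution with this minimal period. The last assertion follows from (7) and (8), because $v$ determines $Z'$. ∎

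### 5.3 The spectrum at a Crapper wave

For (2) we have $Z'=\big((1-be^{-it})/(1+be^{-it})\big)^2$, which gives the maximal inclination $4\arctan b$.

We recall why $\sqrt2-1<b_*<1/2$. The height is even in $t$ and strictly increasing on $(0,\pi)$, and
$$x(t)=t-\frac{4b\sin t}{1+b^2+2b\cos t}.$$
So the curve is embedded exactly when $x>0$ on $(0,\pi)$. There $x$ decreases with $b$. The condition holds at $b=\sqrt2-1$, where $x'\ge0$ and $x'(0)>0$, and hence also slightly beyond. It fails for $b$ near $1/2$ at $t=\pi/2$. In particular, $a_b>3/5$ for $b<b_*$.

**Lemma 12.** *Let $0<b<b_*$. Then $\Gamma_b$ is nondegenerate, and $Q_{\mu,0}$ takes a negative value for every $\mu$. For $\mu=0$ it does so on an even function.*

Nondegeneracy in a symmetric class goes back to [OS]. We give a short proof without symmetry.

*Proof. The linearisation of (8).* Let $\mathcal L=|D|-a\cosh v$. The functions $\frac a2(1+e^{\pm v})$ are the Poisson kernels at $\mp b$. Hence
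$$a\cosh v(t)=2P(2t)-a,$$
where $P$ is the Poisson kernel at $b^2$. Conformal invariance of the Dirichlet integral gives
$$\langle\bar Y|D|Y\rangle\ge\langle P|Y|^2\rangle\quad\text{whenever }\langle PY\rangle=0. \tag{11}$$

The operator $\mathcal L$ preserves the $\pi$-periodic and the $\pi$-antiperiodic functions. If $\eta(t)=Y(2t)$ is real and $\langle PY\rangle=0$, then (11) gives $\langle\eta\mathcal L\eta\rangle\ge a\langle Y^2\rangle$.

A real antiperiodic function has the form $\eta=\operatorname{Re}(e^{it}Y(e^{2it}))$, with $Y$ holomorphic in the disc. Suppose that $Y(b^2)=0$. Then $\zeta Y(\zeta)^2$ has mean zero against both $1$ and $P$. So
$$\langle\eta\mathcal L\eta\rangle=\langle\bar Y|D|Y\rangle-\langle P|Y|^2\rangle+\tfrac{1+a}2\langle|Y|^2\rangle\ge\tfrac{1+a}2\langle|Y|^2\rangle .$$
Thus $\mathcal L$ is positive definite on a subspace of real codimension three.

It is negative definite on $\operatorname{span}(1,v)$. Indeed, $v$ is antiperiodic, $\langle\mathcal L1\rangle<0$, and
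$$\langle v\mathcal Lv\rangle=a\langle v\sinh v-v^2\cosh v\rangle<0 .$$
Therefore $\ker\mathcal L=\mathbb Rv'$.

*Nondegeneracy.* Let $f$ lie in the kernel of $Q_{0,0}$ on mean-zero functions, and deform $\Gamma_b$ with normal velocity $f$. The variation of $H+\frac a2(q^2-1)$ is constant, and this constant is zero by (7). By (8), $\mathcal L\dot v=0$, so $\dot v=Cv'$. It follows that $\dot Z=CZ'+\text{const}$. Hence $f$ is the normal component of a constant vector. This vector is horizontal because $\int f\,ds=0$.

*The case $\mu\in\mathbb Z$.* Let $f$ be the normal velocity of the family (2), parametrised by $a$. It is even and has mean zero. Differentiating $H+\frac a2(q^2-1)=0$ along the family gives $\delta(H+p)=H/a$, where $\delta$ is taken at fixed $a$. The length of one period is $\int e^vdt=2\pi(2/a-1)$. So
$$Q_{0,0}(f)=\frac1a\int Hf\,ds=\frac1a\,\frac{d}{da}\Big(\frac{4\pi}a-2\pi\Big)=-\frac{4\pi}{a^3}<0 .$$

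*The case $\mu\notin\mathbb Z$.* Complex conjugation exchanges $\mu$ and $-\mu$. So we may assume $\mu=-k$ with $0<k\le1/2$. In (9) choose $F$ with
$$F'=e^{-ikt}e^{\omega/2}=\sum_{n\ge0}c_ne^{-i(n+k)t},\qquad c_0=1 .$$
Then $q|F'|^2=1$, and since $a>3/5$,
$$\frac1{2\pi}Q_{-k,0}(Fe^{-i\theta})=1-a\sum_{n\ge0}\frac{|c_n|^2}{n+k}\le1-\frac ak<0. \qquad ∎$$

## 6. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** If $\gamma=0$ and $d=\infty$, apply Lemma 12 and Theorem 2.

In general, $(\gamma,1/d)\to(0,0)$ as $L\to0$. Keep $a=a_b$ fixed. Work first with the lattice $\Lambda_{0,1}$, in the class of $y$-invariant surfaces that are even in $x$. The mode $\nu_1$ is odd. So by Lemmas 8 and 12, the operator $I-D_U\mathcal K$ at $\Gamma_b$ is injective in this class. It is invertible because $D_U\mathcal K$ is compact.

Lemma 7 and the implicit function theorem give two-dimensional waves $\Gamma^L$ that converge to $\Gamma_b$ as $L\to0$. For small $L$ they have minimal period $2\pi$.

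They are also nondegenerate. Indeed, on all $y$-invariant variations the dimension of $\ker(I-D_U\mathcal K)$ is upper semicontinuous, and this kernel always contains the translation mode.

By Lemma 12 and the proof of Lemma 6, the form $Q_{\mu,l}$ of $\Gamma_b$ takes a negative value for some $l>0$. By Lemma 8, this means that $d^2J$ is negative on a variation of frequency $\pm1$ in $\xi_2$. This property persists for $\Gamma^L$. Since $Q_{\mu,0}\le Q_{\mu,l}$, Theorem 2 gives genuinely three-dimensional waves arbitrarily close to $\Gamma^L\times\mathbb R$.

If $\sqrt2-1<b<b_*$, then $\nu_3<0$ somewhere on $\Gamma_b$. The same holds on every $C^1$-close surface. ∎

**Proof of Theorem 3.** Work in the class of surfaces even in $x$, and let $G$ be the circle of $y$-translations.

By Theorem 4, a non-flat $y$-invariant wave is a Crapper wave with some wave number $n$ and parameter $b_n^2=(n-a)/(n+a)$. Since $a<1$, we have $b_n^2>1/3>b_*^2$ for $n\ge2$, and those curves are not embedded. So the class contains exactly three $y$-invariant waves: the flat one, $\Gamma_b\times\mathbb R$, and its half-period translate. Take these as the orbits in Proposition 10.

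The flat state is nondegenerate for every $l$. Indeed, $K_1\in\mathbb Z$ and $a<1$ give $|K|^2-aK_1^2/|K|>0$ for $K\ne0$.

The two Crapper waves are exchanged by a translation that preserves the class and commutes with $G$. So they have the same index,
$$\iota(l)=(-1)^{m_0}\Big(\mathbb I-\sum_{n\ge1}m_n(l)\,[S^1/\mathbb Z_n]\Big),$$
where all indices are now counted on even functions. Lemma 6 holds on even functions with the same proof. Together with Lemma 12, it shows that degenerate values of $l$ exist, that they are discrete and bounded above, and that all jumps have the same sign. Proposition 10 gives a non-compact component $\mathcal C$ that avoids the flat state. By Lemma 11, $\inf_{\mathcal C}\min(\rho,l)=0$.

It remains to show that a wave in this class which is not $y$-invariant is genuinely three-dimensional. If it were invariant in an oblique direction, it would also be invariant in the reflected direction, and hence flat. If it were $x$-invariant, then $u=e_1$, and (1) would make its profile a periodic curve of constant curvature, hence a line. Both cases are excluded. ∎
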